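\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{convention}[thm]{Convention}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\coker}{coker}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\et}{\mathrm{\acute et}}
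\newcommand{\gp}{\mathrm{gp}}

\begin{document}

\title[A Non-Archimedean Torelli Theorem for K3 Surfaces]{A Global Torelli Theorem for Totally Degenerate Non-Archimedean K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a rigid analytic K3 surface with a Kulikov model of type~III we attach a lattice of rank~20 and a homomorphism from this lattice to the multiplicative group of the ground field, analogous to the Tate parameter of an elliptic curve. We prove that these periods determine the surface, and that the only constraint on them is a positivity condition on their valuations. The residue characteristic is arbitrary, and neither the surface nor its reduction is assumed to be projective. The proof constructs smoothings with prescribed periods order by order, and compares different central fibers by sliding singularities across their dual complexes.
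\end{abstract}

\maketitle

\section{Introduction}

By Tate's uniformization theorem, an elliptic curve with split multiplicative reduction over a complete non-archimedean field $K$ is determined by one period $q\in K^\times$, and every $q$ of positive valuation occurs. Complex K3 surfaces are also classified by their periods, whether or not they are algebraic: this is the global Torelli theorem \cite{PSS,BR} together with the surjectivity of the period map \cite{To}. Here we prove both statements for the non-archimedean K3 surfaces that correspond to Tate curves.

The problem goes back to Kontsevich--Soibelman \cite{KS}. They constructed analytic K3 surfaces from integral affine structures with singularities on the sphere, and attached to them periods in $K^\times$. In \cite[\S1.4]{KS} they state the expectation that such a lift of an affine manifold exists under mild conditions, and is unique once its periods are fixed. A Torelli theorem asks for more, because it must also compare surfaces built from different affine spheres.

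Several parts of this picture are known. Over $\C$, Friedman--Scattone \cite{FS} related the periods of a degeneration to the gluing parameters of its central fiber, and Alexeev--Engel \cite{AE} globalized their results. Ruddat--Siebert \cite{RS} computed the periods of the families produced by the Gross--Siebert algorithm \cite{GS}. Log deformations of the central fiber are unobstructed, by Kawamata--Namikawa \cite{KN} and, in mixed characteristic, by Nakkajima \cite{Na}. For log Calabi--Yau surfaces, Karwa--Lai \cite{KL} identified the non-archimedean periods with the periods that appear in the Torelli theorem of Gross--Hacking--Keel \cite{GHK2}. Finally, \emph{polarized} K3 surfaces can be studied through integral models of Shimura varieties and their compactifications \cite{MP1,MP2}.

A general totally degenerate K3 surface, however, has no non-trivial line bundle. It does not define a point of a Shimura variety, and it cannot be turned into a complex surface by embedding a field of definition in $\C$. Our results apply to these surfaces, in every characteristic.

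\subsection*{Overview}

Throughout, $K$ is a complete discretely valued field with ring of integers $R$, uniformizer $t$ and algebraically closed residue field $k$. A \emph{totally degenerate K3 surface} is a $K$-analytic surface $X$ which is the generic fiber of a formal Kulikov model of type~III (Definition~\ref{def:model}). Its Berkovich space $|X|$ has the homotopy type of a 2-sphere. We fix an \emph{orientation}, that is, a generator of $H^2(|X|,\Z)$, and define
\[
\Lambda_X := H^1\big(|X|,\cO_X^\times/K^\times\big), \qquad q_X\colon \Lambda_X \longrightarrow H^2(|X|,K^\times)=K^\times ,
\]
where $q_X$ is the connecting homomorphism. Reversing the orientation replaces $q_X$ by $q_X\circ(-1)$, so it does not change the isomorphism class of $(\Lambda_X,q_X)$.

\begin{definition}
A \emph{period lattice} over $K$ is an even unimodular lattice $\Lambda$ of signature $(2,18)$, together with a homomorphism $q\colon\Lambda\to K^\times$ such that $\val\circ\, q=(\lambda,-)$ for a vector $\lambda\in\Lambda$ with $\lambda^2>0$.
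\end{definition}

\begin{thm}\label{thm:main}
The assignment $X\mapsto(\Lambda_X,q_X)$ is a bijection from isomorphism classes of totally degenerate K3 surfaces over $K$ to isomorphism classes of period lattices over $K$. More precisely:
\begin{enumerate}
\item $\Lambda_X$ has a canonical bilinear form which makes $(\Lambda_X,q_X)$ a period lattice. The integer $\lambda^2$ is the number of triple points of any Kulikov model of $X$.
\item Let $g\colon\Lambda_X\to\Lambda_{X'}$ be an isometry with $q_{X'}\circ g=q_X$. Then there is an isomorphism $f\colon X'\to X$ with $f^*=\pm g\circ w$, where $w$ lies in the group $W_X$ generated by reflections in the vectors of square $-2$ in $\ker q_X$.
\item Every period lattice over $K$ is isomorphic to some $(\Lambda_X,q_X)$.
\end{enumerate}
\end{thm}

The proof has a local part and a global part. In Sections~\ref{sec:kulikov}--\ref{sec:smoothing} we fix the combinatorial type of the central fiber, and show that there is exactly one model of that type with prescribed periods. This is a logarithmic counterpart of Nygaard's Serre--Tate theory for ordinary K3 surfaces \cite{Ny}. In Section~\ref{sec:generic} we show that the periods of a model depend only on its generic fiber.

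Two models with the same periods will usually have different central fibers. In Sections~\ref{sec:flops} and~\ref{sec:torelli} we connect them by a sequence of combinatorial moves. The basic move transfers a singularity of the affine structure along an edge of the dual complex; this is the operation called \emph{moving worms} in \cite{KS}. We find the sequence by applying the complex Torelli theorem to an auxiliary polarized family, whose periods are unrelated to ours. We then show that each move can be carried out on every model of the relevant type, whatever its periods and whatever the characteristic.

\begin{remark}
The existence of a Kulikov model is part of our definition; we do not prove a semistable reduction theorem. Our $q_X$ is modelled on the periods of \cite{KS}, but its definition involves no torus fibration and no logarithm. We neither use nor prove a comparison between the two definitions.
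\end{remark}

\section{Kulikov Surfaces}\label{sec:kulikov}

In this section we describe the central fibers by data which make sense over any algebraically closed field $k$. Over $\C$ this description is found in \cite{GHK2,FS,AE}.

\subsection{Pairs and their presentations}

A \emph{pair} $(V,D)$ is a smooth projective rational surface with an anticanonical cycle of rational curves, possibly irreducible. We always orient the cycle. The blow-up of a node of $D$ is a \emph{corner blow-up}, and the blow-up of a smooth point of $D$ is an \emph{interior blow-up}. Each is again a pair. Every pair has a \emph{toric model}
\[
V\longleftarrow \widetilde V\longrightarrow \overline V ,
\]
in which the first map is a sequence of corner blow-ups, the second is a sequence of interior blow-ups, and $\overline V$ is toric \cite[Proposition~1.3]{GHK1}. The proof uses only elementary transformations of ruled surfaces, and is valid in any characteristic.

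A \emph{presentation} $\Pi$ is the combinatorial record of a toric model. It consists of the corners blown up, the fan of $\overline V$, and the ordered list of boundary components on which the interior blow-ups take place. It determines a lattice $P_\Pi$ with distinguished boundary classes. A pair with presentation $\Pi$ comes with a \emph{marking} $P_\Pi\cong\Pic V$.

A pair is \emph{pointed} if a smooth point of $D$ is chosen on each component $D_j$. Given $L\in\Pic V$, choose a rational section $s_j$ of $L$ on the normalization of each $D_j$, with divisor supported at the chosen point. Let $\varphi(L)\in k^\times$ be the product, over the nodes of $D$, of the ratios $s_{j+1}/s_j$. We call $\varphi\colon\Pic V\to k^\times$ the \emph{period} of the pointed pair. If $L\cdot D_j=0$ for all $j$, then $\varphi(L)=1$ exactly when $L|_D$ is trivial.

\begin{lem}\label{lem:pointed}
For each $\varphi\in\Hom(P_\Pi,k^\times)$ there is a pointed pair with presentation $\Pi$ and period $\varphi$. It is unique up to isomorphism respecting the marking, the orientation and the points.
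\end{lem}

\begin{proof}
Translating the chosen points by $(u_j)\in(k^\times)^r$ multiplies $\varphi(L)$ by $\prod u_j^{L\cdot D_j}$, for suitable coordinates on the $D_j$. For a toric pair, apply $\Hom(-,k^\times)$ to the exact sequence
\begin{equation}\label{eq:toric}
0\to\Pic\overline V\to\Z^r\to\Z^2\to0 .
\end{equation}
This shows that the choices of points, modulo the torus, correspond bijectively to the periods. For an interior blow-up, the value of $\varphi$ on the exceptional class records the position of the center relative to the chosen point. For a corner blow-up it records the position of the chosen point on the new boundary component. In both cases the period is unchanged on pulled-back classes, and the lemma follows.
\end{proof}

\subsection{Changing the presentation}

Let $W(V)$ be the group generated by reflections in the $(-2)$-curves on $V$ which are disjoint from $D$. Call an isometry $\mu\colon P_\Pi\to P_{\Pi'}$ \emph{admissible} if it is induced by an oriented isomorphism between \emph{some} complex pairs with presentations $\Pi$ and $\Pi'$.

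\begin{prop}\label{prop:change}
Let $\mu\colon P_\Pi\to P_{\Pi'}$ be admissible, and let $(V,D)$ be a pair over $k$ with presentation $\Pi$ and marking $m$. Then $(V,D)$ also has presentation $\Pi'$, with a marking $m'$ such that $m'\mu=wm$ for some $w\in W(V)$.
\end{prop}

\begin{proof}
For $k=\C$ this is the weak Torelli theorem \cite[Theorem~1.8]{GHK2}. That theorem says that an isometry which preserves the boundary classes, the generic ample cone and the periods of classes orthogonal to the boundary is induced by an isomorphism, up to an element of $W(V)$. The generic ample cone is deformation invariant, and the complex pairs with a given presentation form a connected family. So the theorem applies to $\mu$, the target pair being supplied by Lemma~\ref{lem:pointed}.

For general $k$, choose points on $D$ and let $\varphi$ be the period. Its image is finitely generated with cyclic torsion, so it embeds in $\C^\times$. Let $V_\C$ be the complex pair with presentation $\Pi$ and the resulting period. Let $Y$ be a corner blow-up of $V$ which dominates $\widetilde V$, with boundary $D_Y$, and let $Y_\C$ be the corresponding blow-up of $V_\C$. We claim that the irreducible curves of negative self-intersection on $Y$ and on $Y_\C$ have the same classes.

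Both surfaces are obtained from toric surfaces with the same fan by the same pattern of blow-ups, so some class $H$ is ample on both. Call a class $E$ with $H\cdot E>0$ a \emph{candidate} if either
\begin{itemize}
\item $E^2=K_Y\cdot E=-1$; or
\item $E^2=-2$, $E$ is orthogonal to every boundary component, and $\varphi(E)=1$.
\end{itemize}
The two surfaces have the same candidates, and by adjunction every negative curve outside the boundary is a candidate.

Every candidate is effective. Indeed $h^2(E)=0$, so in the first case this follows from Riemann--Roch. In the second case $\chi(E)=0$, and $H^1(\cO_Y(E))$ surjects onto $H^1(\cO_{D_Y})=k$ because $h^2(E-D_Y)=h^0(-E)=0$. An effective divisor $E$ of negative square has a component $C$ with $E\cdot C<0$ and $C^2<0$. Hence a candidate $E$ is the class of an irreducible curve if and only if $E\cdot C\ge0$ for every negative curve $C$ with $H\cdot C<H\cdot E$. The claim follows by induction on $H\cdot E$.

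In particular $W(V)=W(V_\C)$. The pair $V_\C$ has a toric model of the required kind. Take $Y_\C$ to dominate this model too, and consider the exceptional curves of its interior blow-ups. By the claim their classes are represented by curves on $Y$, and contracting these is a sequence of interior blow-downs. The resulting pair has Picard number two less than its number of boundary components. A toric model of it therefore involves no interior blow-up, so it is toric. Undoing the extra corner blow-ups gives the required presentation of $V$.
\end{proof}

\subsection{Gluing the pairs}

\begin{definition}
A \emph{Kulikov surface} is a proper normal crossing surface $S$ over $k$ such that:
\begin{enumerate}
\item each component $V_i$ of the normalization, with the preimage $D_i$ of the double locus, is a pair;
\item the dual complex $\Gamma$ is a 2-sphere;
\item along each normalized double curve, the degrees of the two normal bundles add up to $-2$.
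\end{enumerate}
Components may meet themselves. We orient $\Gamma$, which orients every $D_i$. A \emph{type} $\tau$ consists of $\Gamma$ and a presentation for each vertex, subject to (3).
\end{definition}

For an oriented edge $e$ of $\Gamma$, let $\bar e$ be the opposite edge, $p(e)$ the triangle on its left, and $D_e$ the corresponding boundary component of the surface at its tail. Put $P=\bigoplus_i\Pic V_i$. Choosing an orientation of each edge, define
\[
\partial\colon P\to\Z^{\mathrm{edges}},\quad \alpha\mapsto(\alpha\cdot D_e-\alpha\cdot D_{\bar e})_e,\qquad P_0=\ker\partial .
\]
The classes $\xi_i=\sum_e(D_{\bar e}-D_e)$, where $e$ runs over the edges leaving $i$, lie in $P_0$. Let $\Xi$ be their span. All of these depend only on $\tau$.

\begin{convention}
Unless stated otherwise, sheaves on $S$ are taken in the Nisnevich topology. In this topology the branches of $S$ are locally smooth, finite push-forward is exact, and a constant sheaf on a smooth variety has no higher cohomology.
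\end{convention}

The sheaves $\cO_S$ and $\cO_S^\times$, and each constant sheaf $G$, are resolved by their counterparts on the normalized components, double curves and triple points. Hence
\begin{equation}\label{eq:const}
H^*(S,G)=H^*(\Gamma,G),\qquad H^*(S,k)=H^*(S,\cO_S),
\end{equation}
and the orientation identifies $H^2(S,G)$ with $G$. Writing $\cU=\cO^\times/k^\times$, we also obtain an exact sequence
\begin{equation}\label{eq:U}
0\to\cU_S\to\bigoplus_{\text{vertices}}\cU_{V_i}\to\bigoplus_{\text{edges}}\cU_{D_e}\to0 ,
\end{equation}
in which the curves are normalized. Thus a $\cU_S$-torsor is a collection of line bundles on the $V_i$, glued along the double curves by isomorphisms which are defined up to scalars. It follows that
\[
H^0(S,\cU_S)=0,\qquad H^1(S,\cU_S)=P_0,\qquad H^2(S,\cU_S)=\coker\partial .
\]
The \emph{period} of $S$ is the connecting homomorphism $\psi_S\colon P_0\to H^2(S,k^\times)=k^\times$.

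\begin{lem}\label{lem:glue}
For each type $\tau$ and each $\psi\in\Hom(P_0,k^\times)$ there is a Kulikov surface $S_\tau(\psi)$ of type $\tau$ and period $\psi$. It is unique up to isomorphism respecting the markings.
\end{lem}

\begin{proof}
Choose a point on each double curve, away from the triple points. An isomorphism of projective lines is fixed by three points, so $S$ is determined by its pointed components. By Lemma~\ref{lem:pointed} these correspond to an arbitrary character $\varphi=\prod\varphi_i$ of $P$.

Given $\alpha\in P_0$, glue its components by matching the sections $s_j$ used to define the $\varphi_i$. The resulting cocycle at a triple point is the product of the three ratios $s_{j+1}/s_j$ there, so $\psi_S=\varphi|_{P_0}$. Moving the chosen points multiplies $\varphi$ by an arbitrary character which factors through $\partial$. As $k^\times$ is divisible, these are all the characters trivial on $P_0$, and every $\psi$ extends to $P$.
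\end{proof}

The sheaf $T^1_S=\mathcal{E}xt^1(\Omega^1_S,\cO_S)$ is a line bundle of multidegree zero on the double locus. Its class on the cycle $D_i$ is $\psi_S(\xi_i)^{\pm1}$, since both are given by the product of the normal bundles of $D_i$ in $V_i$ and in the union of the other branches. These cycles generate the homology of the graph of double curves. So, as in \cite{FS}, $T^1_S$ is trivial if and only if $\psi_S(\Xi)=1$. In this case $S$ is called \emph{$d$-semistable}.

\subsection{Complex degenerations}

We shall use the following results of Friedman \cite{Fr} and Friedman--Scattone \cite{FS}; see also \cite[\S\S3--4]{AE}.

\begin{thm}\label{thm:FS}
Let $S$ be a $d$-semistable complex Kulikov surface.
\begin{enumerate}
\item The Kuranishi space of $S$ has a smooth smoothing component, in which the singular fibers lie over a smooth divisor. A disc transverse to this divisor gives a Kulikov model of a family of K3 surfaces.
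\item The orientation class of $\Gamma$ gives a primitive isotropic vector $\delta$ in $H^2$ of a nearby fiber. Put $L=\delta^\perp/\delta$. The logarithm of the monodromy is $x\mapsto(x,\ell)\delta-(x,\delta)\ell$ for some $\ell\in L$, and $\ell^2$ is the number of triple points.
\item Restriction to a nearby fiber gives an isometry $P_0/\Xi\cong\ell^\perp\subset L$.
\item Near the cusp $\delta$, the quotient of the period domain by the isometries which fix $\delta$ and act trivially on $L$ is open in the torus $\Hom(L,\C^\times)$. Attach to this torus the divisor $\Hom(\ell^\perp,\C^\times)$ given by the ray through $\ell$. The period map extends over the smoothing component and sends the origin to $\psi_S$. Near the origin it is a cyclic cover branched along this divisor, whose degree is the divisibility of $\ell$.
\end{enumerate}
\end{thm}

Applying this to the complex surface $S_\tau(1)$ shows that, for every type, $P_0/\Xi$ is a torsion-free lattice of signature $(1,18)$. We write $L_\tau$ for the overlattice $L$.

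\section{Log Structures and the Period Lattice}\label{sec:lattice}

The lattice $P_0/\Xi$ has rank 19, and the remaining period comes from a log structure. Let $S$ be $d$-semistable of type $\tau$. The log structures of semistable type on $S$ over the log point correspond to the trivializations of $T^1_S$ \cite{KN,FK,Ol}. They form a torsor under $k^\times$, which acts by rescaling $t$. Fix one such log structure $M$, and put
\[
K_0^\times=k^\times\cdot t^{\Z},\qquad \cT=M^{\gp}/K_0^\times,\qquad \cZ=\nu_*\Z/\Z ,
\]
where $\nu$ is the normalization. There is an exact sequence
\begin{equation}\label{eq:T}
0\to\cU_S\to\cT\to\cZ\to0 .
\end{equation}

\subsection{A combinatorial description}

Let $A$ be the orthogonal sum of $P$ and the lattice with orthonormal basis the triangles of $\Gamma$. It is unimodular. Let $U\subset A$ be spanned by the vectors
\[
u_e=D_e-D_{\bar e}+p(e)-p(\bar e),
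\]
and let $\lambda\in U^\perp$ be the sum of all the triangles. The lattice $U^\perp/U$ below is the one which computes the weight two part of Steenbrink's spectral sequence \cite{St}.

\begin{prop}\label{prop:lattice}
We have $U\subset U^\perp$, and $H^1(S,\cT)$ is canonically isomorphic to $\Lambda_\tau:=U^\perp/U$. Moreover:
\begin{enumerate}
\item the map $H^1(S,\cT)\to H^1(S,\cZ)=H^2(S,\Z)=\Z$ is $(\lambda,-)$, and $\lambda^\perp=P_0/\Xi$;
\item $\Lambda_\tau$ is even and unimodular of signature $(2,18)$;
\item $\coker\partial$ is cyclic, generated by the boundary of any triangle, and its order is the divisibility $\kappa$ of $\lambda$ in $\Lambda_\tau$;
\item $H^0(S,\cT)=H^2(S,\cT)=0$.
\end{enumerate}
\end{prop}

We fix the universal sign in the identification $H^2(S,\Z)=\Z$ so that (1) holds.

\begin{proof}
Let $S^\circ$ be the complement of the triple points. A \emph{framing} of a $\cT$-torsor on $S$ is a trivialization over $S^\circ$ of the induced $\cZ$-torsor. On $S^\circ$ the sheaf $\cZ$ is a sum of constant sheaves $\Z$, one for each double curve. So framings exist, and any two differ by an integral 1-cochain on $\Gamma$.

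A framing reduces the torsor over $S^\circ$ to a $\cU_S$-torsor. Line bundles on $V_i$ extend uniquely across the corners. Hence this reduction consists of a class $\alpha\in P$ and gluing maps $g_e\colon\alpha|_{D_e}\to\alpha|_{D_{\bar e}}$, defined up to scalars and invertible away from the triple points.

Near a triple point $p$ write $t=xyz$, where $x,y,z$ vanish on the branches $V_1,V_2,V_3$, taken in positive order. Trivialize the torsor near $p$. The framing is then given by $x^a$, $y^b$, $z^c$ along $V_1\cap V_2$, $V_2\cap V_3$, $V_3\cap V_1$. Changing the trivialization alters $(a,b,c)$ by an arbitrary triple with sum zero. Thus $n_p=a+b+c$ is a complete local invariant of the framed torsor, whose local automorphisms are the sections of $\cU_S$.

For $(a,b,c)=(1,0,0)$, the line bundles on $V_1,V_2,V_3$ are generated at $p$ by $y^{-1}$, $x$ and $1$. Since $y^{-1}=zx$ in $\cT$, the three gluing maps are multiplication by $z$, $x$ and $y$. In general, therefore, each of the three gluing maps has order $n_p$ at $p$.

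Conversely, by \eqref{eq:U}, a $\cU_S$-torsor on a punctured neighbourhood of $p$ is determined by the orders of its three gluing maps, and its automorphisms extend across $p$. So framed torsors are the same as $\cU_S$-torsors on $S^\circ$ whose three orders agree at each triple point. Given $\alpha$ and the $n_p$, the map $g_e$ must have orders $n_{p(e)}$ and $-n_{p(\bar e)}$ at the two ends of the double curve. Such a map is unique up to a scalar, and it exists if and only if
\[
\alpha\cdot D_e-\alpha\cdot D_{\bar e}+n_{p(e)}-n_{p(\bar e)}=0 .
\]
This identifies the classes of framed torsors with $U^\perp$. The same local calculation shows that changing the framing by one along $e$ adds $u_e$. Hence $U\subset U^\perp$ and $H^1(S,\cT)=U^\perp/U$.

The induced $\cZ$-torsor is classified by the 2-cochain $(n_p)$, that is, by $\sum n_p$. So the cohomology sequence of \eqref{eq:T} is
\begin{multline}\label{eq:long}
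0\to H^0(\cT)\to\Z^{\mathrm{vertices}}/\Z\xrightarrow{\ i\mapsto\pm\xi_i\ }P_0\to\Lambda_\tau\\
\xrightarrow{(\lambda,-)}\Z\to\coker\partial\to H^2(\cT)\to0 .
\end{multline}
This proves (1). By Theorem~\ref{thm:FS}, and since $\lambda^2>0$, the lattice $\Lambda_\tau$ is torsion-free of signature $(2,18)$. Therefore $U$ is saturated in $A$, and $U^\perp/U$ is unimodular. For $(\alpha,n)\in U^\perp$ we have, modulo 2,
\[
\alpha^2\equiv\sum_{\text{edges}}\alpha\cdot(D_e+D_{\bar e})\equiv\sum_{\text{edges}}(n_{p(e)}+n_{p(\bar e)})=3\sum_p n_p\equiv\sum_p n_p^2 .
\]
This proves (2).

Let $E$ be the number of edges, so that there are $2E/3$ triangles and $2+E/3$ vertices. We have $\rk\Pic V_i=10-D_i^2$ and $\sum D_i^2=2E$, which gives $\rk A=20+2E$. As $U^\perp/U$ has rank 20, the vectors $u_e$, one for each edge, form a basis of $U$. Pairing with them is then a surjection $A\to\Z^{\mathrm{edges}}$, so the boundaries of the triangles generate $\coker\partial$. Adjacent triangles give the same generator, because $u_e\in U^\perp$. An integer $m$ kills this generator if and only if some $(\alpha,n)\in U^\perp$ has $\sum n_p=m$, that is, if and only if $\kappa$ divides $m$. This proves (3).

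Finally, $-\xi_i$ is the sum of the $u_e$ over the edges leaving $i$, so $H^0(\cT)=0$ by \eqref{eq:long}. The image of $\Z$ in $\coker\partial$ has order $\kappa$, so $H^2(\cT)=0$.
\end{proof}

\subsection{Comparison with differential forms}

Let $\Omega$ be the sheaf of log 1-forms of $S$ over the log point, and let $\Theta$ be its dual.

\begin{lem}\label{lem:dlog}
We have $H^0(S,\Theta)=H^2(S,\Theta)=0$. Moreover the map
\[
H^1(S,\Theta)\to\Hom\big(\Lambda_\tau,H^2(S,\cO_S)\big),\qquad\theta\mapsto\big(\alpha\mapsto\theta\cup\dlog\alpha\big)
\]
is an isomorphism.
\end{lem}

\begin{proof}
Let $\Omega'$ be $\Omega^1_S$ modulo torsion. There are exact sequences
\[
0\to\Omega'\to\bigoplus\Omega^1_{V_i}\to\bigoplus\Omega^1_{D_e}\to0,\qquad 0\to\Omega'\to\Omega\to\nu_*\cO/\cO_S\to0 ;
\]
see \cite{Fr}. Their exactness can be checked monomial by monomial, in any characteristic. The map $\dlog$ sends \eqref{eq:U} and \eqref{eq:T} to these two sequences.

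On a smooth rational curve or surface, $\Omega^1$ has cohomology $\Pic\otimes\, k$, concentrated in degree one. Together with \eqref{eq:const}, this shows that $\dlog$ induces an isomorphism $R\Gamma(S,\cT)\otimes^L k\cong R\Gamma(S,\Omega)$. By Proposition~\ref{prop:lattice} the only cohomology of $\Omega$ is $H^1(S,\Omega)=\Lambda_\tau\otimes k$.

The dualizing sheaf of $S$ is trivial on each $V_i$ and has a non-zero section by \eqref{eq:const}, so it is trivial. The lemma now follows from Serre duality.
\end{proof}

\section{Smoothing with Prescribed Periods}\label{sec:smoothing}

In this section we classify the models of a fixed type.

\begin{definition}\label{def:model}
A \emph{Kulikov model} is a proper flat formal $R$-scheme $\cX$ whose central fiber $S$ is a Kulikov surface, and which is \'etale locally of the form $x=t$, $xy=t$ or $xyz=t$ in formal affine 3-space. A \emph{model of type $\tau$} is a Kulikov model together with an orientation and presentations of type $\tau$ on $S$.
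\end{definition}

The generic fiber $X$ is smooth and proper. Since $H^1(S,\cO_S)=0$ and the dualizing sheaf of $S$ is trivial, $X$ is a K3 surface.

Give $R_n=R/t^{n+1}$ the log structure generated by $t$. Its associated group is $K_n^\times=K^\times/(1+t^{n+1}R)$. Let $(\cX_n,M_n)$ be a log smooth lift of $(S,M)$ to $R_n$. The kernel of the surjection $M_n^{\gp}/K_n^\times\to\cT$ is an iterated extension of copies of $\cO_S/k$, which has no cohomology by \eqref{eq:const}. Hence
\begin{equation}\label{eq:rigid}
H^1(S,M_n^{\gp}/K_n^\times)=\Lambda_\tau ,
\end{equation}
and the connecting homomorphism is a map $q_n\colon\Lambda_\tau\to K_n^\times$ with $\val\circ\, q_n=(\lambda,-)$. The restriction of $q_0$ to $\lambda^\perp$ is $\psi_S$. A Kulikov model is the same as a compatible system of such lifts. Its \emph{period} is the limit $q_\cX\colon\Lambda_\tau\to K^\times$ of the maps $q_n$.

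\begin{prop}\label{prop:local}
Let $\tau$ be a type, and let $q\colon\Lambda_\tau\to K^\times$ satisfy $\val\circ\, q=(\lambda,-)$. There is a model of type $\tau$ with period $q$. It is unique up to isomorphism respecting the markings.
\end{prop}

\begin{proof}
We first treat the central fiber. Let $\psi$ be the reduction of $q|_{\lambda^\perp}$ modulo $t$. By Lemma~\ref{lem:glue} the central fiber must be $S=S_\tau(\psi)$, which is $d$-semistable.

Rescaling its log structure by $c\in k^\times$ multiplies $q_0(\alpha)$ by $c^{\pm(\lambda,\alpha)}$. So some log structure has $q_0\equiv q$, and any two such differ by a root of unity $\zeta$ with $\zeta^\kappa=1$. We show that they are related by an automorphism of $S$.

By Proposition~\ref{prop:lattice}(3) there is a character of $\coker\partial$ which takes the value $\zeta$ on the boundary of each triangle. Write it as a function $e\mapsto c_e$ on oriented edges, with $c_{\bar e}=c_e^{-1}$. Translating a chosen point on each $D_e$ by $c_e$ does not change the periods of the pointed components. By Lemma~\ref{lem:pointed}, each $V_i$ therefore has an automorphism which acts trivially on $\Pic V_i$ and translates each $D_e$ by $c_e$. These glue to an automorphism of $S$. At a triple point it scales the three coordinate axes by factors with product $\zeta^{\pm1}$, so it scales $T^1_S$ by $\zeta^{\pm1}$. This automorphism or its inverse identifies the two log structures.

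Now suppose that $\cX_{n-1}$ has been constructed with $q_{n-1}\equiv q$. By \cite[Proposition~3.14]{KK} and Lemma~\ref{lem:dlog}, its lifts to $R_n$ exist, have no infinitesimal automorphisms, and form a torsor under $H^1(S,\Theta)$. Twisting a lift by a cocycle $(\theta_{ab})$ changes the gluing of $M_n^{\gp}$ by
\[
m\mapsto m\cdot\big(1+t^n\theta_{ab}(\dlog m)\big).
\]
Represent $\alpha\in\Lambda_\tau$ by a cochain $(m_{ab})$ in $M_n^{\gp}$. The twist changes its coboundary by the factor $1+t^n\theta_{ab}(\dlog m_{bc})$. So $q_n(\alpha)$ is multiplied by $1+t^n(\theta\cup\dlog\alpha)$, where $H^2(S,\cO_S)=k$ by \eqref{eq:const}. By Lemma~\ref{lem:dlog} exactly one lift has $q_n\equiv q$. Passing to the limit proves the proposition.
\end{proof}

\section{Periods of the Generic Fiber}\label{sec:generic}

We now show that the period lattice of a model is an invariant of its generic fiber. This will prove Theorem~\ref{thm:main}(1). We use Berkovich's theorem that the generic fiber of a semistable formal scheme deformation retracts onto the dual complex of its central fiber \cite{Be99}.

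\begin{prop}\label{prop:intrinsic}
Let $\cX$ be a model of type $\tau$ with generic fiber $X$, oriented by $\Gamma$. There is a natural isomorphism $\iota_\cX\colon\Lambda_\tau\to\Lambda_X$ with $q_X\circ\iota_\cX=q_\cX$.
\end{prop}

\begin{proof}
Identify the Nisnevich sites of $S$ and $\cX$, and put $\cM=\cO_\cX[1/t]^\times$. By \eqref{eq:const} and passage to the limit, the inclusion $1+tR\to1+t\cO_\cX$ is an isomorphism on cohomology. So, as in \eqref{eq:rigid}, we have $H^1(S,\cM/K^\times)=\Lambda_\tau$, and the connecting homomorphism is $q_\cX$.

For $Y$ separated, \'etale and of finite type over $\cX$, let $F(Y)$ be the cone of
\[
R\Gamma(|Y_K|,K^\times)\longrightarrow R\Gamma_\et(Y_K,\Gm).
\]
The second term satisfies Nisnevich descent. To see that the first does, it suffices to check excision for an \'etale map which is an isomorphism over a closed subset $Z$ of the central fiber \cite[\S3.1]{MV}. Such a map induces a map of compact spaces which is a homeomorphism over the open tube of $Z$ \cite[Lemma~4.4]{Be94}. On both sides the relative cohomology is the compactly supported cohomology of this tube, as required.

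The first term sheafifies to $K^\times$, because locally the dual complex is a simplex. The second has cohomology sheaves $\cM$ and $0$ in degrees $0$ and $1$, because $\cX$ is regular and so line bundles on the generic fiber extend. Hence the cohomology sheaves of $F$ in degrees at most one reduce to $\cM/K^\times$ in degree zero, and
\[
H^1(F(\cX))=H^1(S,\cM/K^\times).
\]
Line bundles on $X$ are locally trivial on $|X|$, so the same argument on $|X|$ gives $H^1(F(\cX))=\Lambda_X$. Both identifications commute with the connecting maps to $H^2(|X|,K^\times)$.
\end{proof}

\begin{prop}\label{prop:form}
The bilinear form on $\Lambda_X$ induced by $\iota_\cX$ is independent of $\cX$.
\end{prop}

\begin{proof}
The subgroup $\lambda^\perp=\ker(\val\circ\, q_X)$ is independent of $\cX$. We first show that the pairing $\Lambda_X\times\lambda^\perp\to\Z$ is too.

Let $\overline X$ be the base change of $X$ to a completed algebraic closure of $K$, and let $n$ be invertible in $k$. The Kummer sequences for the two terms of $F$ define a Chern class
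\[
c_1\colon\Lambda_X\to H^2_\et(\overline X,\mu_n)\big/H^2(|\overline X|,\mu_n),
\]
which depends only on $X$. We claim that, for $\alpha\in\Lambda_X$ and $\beta\in\lambda^\perp$, any representatives of $c_1(\alpha)$ and $c_1(\beta)$ have cup product $(\alpha,\beta)$ in $H^4_\et(\overline X,\mu_n^{\otimes2})=\Z/n$.

Represent $\beta$ by $(\beta_i)\in P_0=H^1(S,\cO_\cX^\times/R^\times)$. Since $R^\times$ is $n$-divisible, the construction of $c_1(\beta)$ can be carried out on $\cX$. Every representative of $c_1(\beta)$ is thus pulled back from a class in $H^2_\et(S,\mu_n)$ which restricts to $c_1(\beta_i)$ on each $V_i$. As $S\setminus S^\circ$ is finite, this class lifts to $H^2_{\et,c}(S^\circ,\mu_n)$.

The cohomology of $\overline X$ is that of the complex of nearby cycles on $S$ \cite{Be94,Hu}. The cup product therefore depends only on the restriction of $c_1(\alpha)$ to the generic fiber of $\cX^\circ=\cX|_{S^\circ}$. The dual complex of $S^\circ$ is a graph, so over $\cX^\circ$ the class $\alpha$ comes from a line bundle. Its components $\alpha_i\in\Pic V_i$ are those of a representative $((\alpha_i),(n_p))\in U^\perp$ of $\alpha$.

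It follows that the cup product is the image of $(\alpha_i\cdot\beta_i)_i$ under
\[
\bigoplus_i\Z/n=H^4_{\et,c}(S^\circ,\mu_n^{\otimes2})\longrightarrow H^4_\et(\overline X,\mu_n^{\otimes2})=\Z/n .
\]
This map is the sum, because it sends the class of a smooth point of $S$ to the class of a lift of that point. As $(\alpha,\beta)=\sum\alpha_i\cdot\beta_i$, the claim follows.

The line through $\lambda$ is the orthogonal complement of $\lambda^\perp$, so it is independent of $\cX$. The vector $\lambda$ is singled out on this line by two conditions: $\val q_X(\lambda)>0$, and its divisibility is the index of $\val q_X(\Lambda_X)$ in $\Z$. Finally $\lambda^2=\val q_X(\lambda)$. These data determine the form.
\end{proof}

\section{Elementary Modifications}\label{sec:flops}

Next we change the model while keeping the generic fiber. The operations are the classical ones \cite{SB,FS}, and our task is to follow the periods through them.

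\begin{definition}
Let $E\subset S$ be a smooth rational curve of one of the following kinds. The \emph{elementary modification} $S^+$ of $S$ along $E$ is defined as follows.
\begin{description}
\item[Type 0] $E$ is a $(-2)$-curve disjoint from the double locus. Then $S^+=S$.
\item[Type I] $E$ is a $(-1)$-curve not in the double locus, meeting $D_e$ in one point. Contract $E$, and blow up the corresponding point of $D_{\bar e}$.
\item[Type II] $E$ is a double curve with self-intersection $-1$ on both sides. Contract it on both sides, blow up the two corners opposite its ends, and glue the two new curves. This flips an edge of $\Gamma$.
\end{description}
Let $E^+\subset S^+$ be the new curve, with $E^+=E$ in type 0. The \emph{transform} of $\beta\in P_0(S)$ is the class $\beta^+\in P_0(S^+)$ which agrees with $\beta$ away from $E$ and $E^+$, and satisfies $\beta^+\cdot E^+=-\beta\cdot E$.
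\end{definition}

There is at most one such class, because $E^+$ has non-zero self-intersection on each branch containing it. In type~0 the transform is the reflection $s_E$. In type~II the gluing of the new curves is supplied by the construction below. A modification of type~I moves one singularity of the affine structure on $\Gamma$ from the tail of $e$ to its head.

\begin{prop}\label{prop:flop}
Let $\cX$ be a Kulikov model of $X$, and let $E\subset S$ be as above. If $E$ has type~0, assume that $q_\cX(E)\ne1$. Then $X$ has a Kulikov model $\cX^+$ with central fiber $S^+$. The isometry $\iota_{\cX^+}^{-1}\circ\iota_\cX$ preserves $\lambda$, and is given on $\lambda^\perp$ by $\beta\mapsto\beta^+$.
\end{prop}

\begin{proof}
Contracting $E$ on the normalization and regluing gives a morphism $\pi\colon S\to\overline S$ with $R\pi_*\cO_S=\cO_{\overline S}$. Such a morphism extends to every infinitesimal deformation of $S$ \cite{CvS}, so we obtain a contraction $\cX\to\overline\cX$. In each case we describe the complete local ring of $\overline\cX$ at the image of $E$.

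In type~0 we have a simultaneous resolution of a deformation of an $A_1$ singularity. By \cite{Ar} the equation is $xy=z(z-a)$ with $a\in tR$; compare \cite[\S4]{LM}. If $a=0$ then $E$ lifts to a divisor on $\cX$, and $q_\cX(E)=1$. Hence $a\ne0$.

In type~I the surface $\overline S$ has normal crossings, so the equation is $xy=tf(z)$. The reduction of $f$ is a local expression for a section of $T^1_{\overline S}$ with no other zeros. This line bundle has degree one on the double curve, so we may take $f=z$.

In type~II let $V_1,V_2$ be the branches containing $E$, and let $V_3,V_4$ be the branches through its ends. The divisors $V_1+V_3$, $V_2+V_4$, $V_1+V_4$ and $V_2+V_3$ have degree zero on $E$. They are therefore cut out near $E$ by functions $x,y,z,w$, which we can scale so that $xy=zw=t$. These functions generate the maximal ideal of $\overline S$, so these are the equations of $\overline\cX$.

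Thus in each case we have a singularity $xy=fg$ with class group $\Z$. Its two small resolutions are the blow-ups of $(x,f)$ and $(x,g)$. One of them is $\cX$; let $\cX^+$ be the other. Nisnevich locally on $\overline\cX$, it is the blow-up of the image of an effective divisor of degree one on $E$. It is therefore a formal algebraic space with generic fiber $X$. The equations show that it is semistable with central fiber $S^+$. Since $S^+$ is a scheme, $\cX^+$ is a formal scheme.

By Propositions~\ref{prop:intrinsic} and~\ref{prop:form}, the map $\iota_{\cX^+}^{-1}\circ\iota_\cX$ is an isometry preserving $\lambda$. Let $\beta\in P_0=H^1(S,\cO_\cX^\times/R^\times)$. Over a small Nisnevich neighbourhood of $\pi(E)$ the dual complex is contractible, so $\beta$ is represented there by a line bundle $\mathcal L$. The strict transform of $\mathcal L$ on $\cX^+$ has degree $-\beta\cdot E$ on $E^+$, since the two resolutions have opposite ample generators in the class group. Gluing it to $\beta$ away from $E$ gives a class on $\cX^+$ which satisfies the definition of $\beta^+$. It has the same image in $\Lambda_X$ as $\beta$.
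\end{proof}

\section{The Torelli Theorem}\label{sec:torelli}

\subsection{Moves between types}

A \emph{move} from $\tau$ to $\tau'$ is one of the following.
\begin{enumerate}
\item[(A)] An oriented isomorphism of dual complexes, together with admissible changes of presentation at the vertices, compatible with the boundary classes.
\item[(B)] A modification of type~I along the last exceptional curve of a presentation, where this curve meets a boundary component that survives in $V_i$. That blow-up is deleted from the list, and the new one is appended to the list at the other end of the edge.
\item[(C)] A modification of type~II, where $\tau$ and $\tau'$ are induced by the same presentations of the common corner blow-ups of the components.
\item[(D)] Reversal of the orientation.
\end{enumerate}

Moves (B) and (C) can be performed on \emph{every} surface of type $\tau$, because the curve concerned is always irreducible. Each move induces an isometry $\Lambda_\tau\to\Lambda_{\tau'}$ which preserves $\lambda$. For (A) this comes from the isometry of $A$. For (B) and (C) it is given by Proposition~\ref{prop:flop}, and the formula there does not depend on the model. For (D) we take multiplication by $-1$ on $H^1(S,\cT)$.

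The next result refines \cite[Theorem~0.6]{FS} by keeping track of the isometry. We follow the method of that paper.

\begin{prop}\label{prop:moves}
Every isometry $\gamma\colon\Lambda_\tau\to\Lambda_{\tau'}$ which preserves $\lambda$ is induced by a sequence of moves.
\end{prop}

\begin{proof}
Such an isometry is determined by its restriction to $\lambda^\perp=\ell^\perp$. Suppose first that this restriction extends to an isometry $L_\tau\to L_{\tau'}$ which preserves $\ell$.

Choose a primitive $h\in\ell^\perp$ with $h^2>0$, and a character $\psi\colon\ell^\perp\to\C^\times$ with kernel $\Z h$. Consider the complex surfaces $S_\tau(\psi)$ and $S_{\tau'}(\psi\gamma^{-1})$. By Theorem~\ref{thm:FS}(4) their smoothing components are cyclic covers of the same germ, with the same degree and branch divisor. We may therefore identify them. Choose a very general disc transverse to the boundary, inside the hypersurface on which the character $h$ equals $1$.

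We obtain two complex Kulikov models $\cY$ and $\cY'$. Over the punctured disc there is an isometry $\tilde\gamma$ between their variations of Hodge structure, which preserves $\delta$ and induces $\gamma$ on $\ell^\perp$. The class $h$ lifts to a line bundle which generates the Picard group of a very general fiber. After changing the sign of $h$ and shrinking the disc, this bundle is ample on the smooth fibers of $\cY$. Its image under $\epsilon\tilde\gamma$ is ample on those of $\cY'$, for one sign $\epsilon$.

By the complex Torelli theorem, $\epsilon\tilde\gamma$ is induced by an isomorphism of polarized families over the punctured disc. This isomorphism is meromorphic at the origin, since both families are bimeromorphic to projective ones and the scheme of polarized isomorphisms is finite. By Shepherd-Barron's theorem \cite[Corollary~3.1]{SB}, such a bimeromorphic map between Kulikov models is a composite of elementary modifications. None of them has type~0, since the limit period $\psi$ is unchanged by modifications and its kernel contains no vector of square $-2$.

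Before each modification of type~I, choose a toric model of the contracted component, and regard the contracted curve as a last blow-up. Before each modification of type~II, choose toric models of the common corner blow-ups. These choices are moves (A), and the modifications then become moves (B) and (C). A class and its transform have the same restriction to a nearby fiber, so the resulting sequence induces $\epsilon\gamma$ on $\ell^\perp$. If $\epsilon=-1$ it also reverses $\delta$, and we finish with a move (D).

Now let $\gamma$ be arbitrary. The vectors $\ell\in L_\tau$ and $\ell\in L_{\tau'}$ have the same square, namely $\lambda^2$. They also have the same divisibility, since this is determined by the square and the discriminant of $\ell^\perp$. By Eichler's criterion some isometry $L_\tau\to L_{\tau'}$ preserves $\ell$. The case already treated gives a sequence of moves, which induces some $\gamma_0\colon\Lambda_\tau\to\Lambda_{\tau'}$.

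The automorphism $\gamma_0^{-1}\gamma$ of the unimodular lattice $\Lambda_\tau$ fixes $\lambda$, so it acts trivially on the discriminant group of $\lambda^\perp$. Its restriction to $\lambda^\perp$ therefore extends to an isometry of $L_\tau$ which fixes $\ell$. Hence $\gamma_0^{-1}\gamma$ is also induced by moves, and so is $\gamma$.
\end{proof}

\subsection{Performing the moves on a model}

\begin{lem}\label{lem:perform}
Let $\cX$ be a model of $X$ of type $\tau$, and let $\gamma\colon\Lambda_\tau\to\Lambda_{\tau'}$ be induced by a sequence of moves. Then $X$ has a model $\cX^+$ of type $\tau'$ such that
\[
q_{\cX^+}\circ\gamma=q_\cX\qquad\text{and}\qquad\iota_{\cX^+}\circ\gamma\in\pm W_X\circ\iota_\cX .
\]
\end{lem}

\begin{proof}
It suffices to treat one move. For (D) we keep the model and reverse its orientation. For (B) and (C) we apply Proposition~\ref{prop:flop}.

For (A), Proposition~\ref{prop:change} shows that the central fiber $S$ also has type $\tau'$. The change of marking differs from $\gamma$ by a product of reflections $s_E$ in curves of type~0, and we remove these one at a time. If $q_\cX(E)\ne1$, Proposition~\ref{prop:flop} gives a model with the same central fiber for which $\iota_\cX$ is replaced by $\iota_\cX\circ s_E$. If $q_\cX(E)=1$, then $q_\cX\circ s_E=q_\cX$ and $\iota_\cX\circ s_E\in W_X\circ\iota_\cX$, so no change is needed.
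\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Choose models $\cX$ and $\cX'$ of the two surfaces, of types $\tau$ and $\tau'$, with the given orientations. The isometry $\gamma=\iota_{\cX'}^{-1}\circ g\circ\iota_\cX$ preserves the periods, and hence $\lambda$. By Proposition~\ref{prop:moves} and Lemma~\ref{lem:perform}, $X$ has a model $\cX^+$ of type $\tau'$ with $q_{\cX^+}=q_{\cX'}$. By Proposition~\ref{prop:local} there is an isomorphism $\cX'\to\cX^+$ respecting the markings. Its generic fiber $f$ satisfies $f^*\circ\iota_{\cX^+}=\iota_{\cX'}$. The second relation in Lemma~\ref{lem:perform} now gives $f^*\in\pm g\circ W_X$.
\end{proof}

\subsection{Surjectivity}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
By Eichler's criterion, the pair $(\Lambda,\lambda)$ is determined by the divisibility $\kappa$ of $\lambda$ and the integer $d\ge1$ with $\lambda^2=2d\kappa^2$. By Proposition~\ref{prop:local} it suffices to find a type with these invariants.

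For $2\le r\le6$ there is a pair whose boundary is a cycle of $r$ curves of square $-1$. For $r=6$ it is toric. To pass from $r$ to $r-1$, contract a boundary curve and make an interior blow-up on each of its two neighbours. For $r=6$ the cokernel of $\Pic V\to\Z^r$ is $\Z^2$ by \eqref{eq:toric}, and it is generated by any two adjacent basis vectors. For $r=5$ the two exceptional curves kill a basis of this group, so the cokernel vanishes. It then vanishes for smaller $r$ as well.

Suppose that $\kappa=1$. If $d=1$, let $\Gamma$ consist of two triangles glued along their boundaries. If $d\ge2$, let $\Gamma$ be the boundary of the chain of tetrahedra $[i,i+1,i+2,i+3]$, where $1\le i\le d-1$. In both cases there are $2d$ triangles, every valence is at most 6, and some two adjacent vertices have valence at most 5. Place the above pairs at the vertices.

Call a vertex \emph{null} if all the edges through it vanish in $\coker\partial$. Vertices of valence at most 5 are null. If two vertices of a triangle are null then so is the third, since two adjacent edges through it vanish. Hence every vertex is null and $\coker\partial=0$. By Proposition~\ref{prop:lattice}(3), $\lambda$ is primitive.

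For general $\kappa$, take a complex Kulikov model of the type just constructed, make a base change of order $\kappa$, and pass to the standard resolution \cite{Fr2}. This multiplies the number of triple points by $\kappa^2$ and does not change $\ell^\perp$. For the new type, $\lambda$ has square $2d\kappa^2$ and $\lambda^\perp$ has discriminant $2d$, so $\lambda$ has divisibility $\kappa$.
\end{proof}

\section{Examples}

\subsection{Picard groups}

Since $H^1(|X|,K^\times)=0$, the sequence defining $q_X$ shows that
\[
\Pic X=\ker q_X .
\]
By the proof of Proposition~\ref{prop:form}, the intersection form is the restriction of the form on $\Lambda_X$.

\begin{cor}
Let $N$ be a primitive sublattice of the even unimodular lattice $\Lambda$ of signature $(2,18)$, and suppose that $N^\perp$ contains a vector $\lambda$ of positive square. Then $N$ is the Picard lattice of a totally degenerate K3 surface over $K$.
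\end{cor}

\begin{proof}
The group $R^\times$ has infinite rank, so there is an injective homomorphism $\chi\colon\Lambda/N\to R^\times$. Apply Theorem~\ref{thm:main}(3) to $q(\alpha)=t^{(\lambda,\alpha)}\chi(\alpha)$.
\end{proof}

Taking $N=0$ gives surfaces with no non-trivial line bundle. At the other extreme, $q(\alpha)=t^{(\lambda,\alpha)}$ gives surfaces of Picard number 19.

\subsection{Automorphisms}

By Theorem~\ref{thm:main}(2), every isometry of $\Lambda_X$ which preserves $q_X$ is induced by an automorphism, up to sign and $W_X$. Over $\C$, McMullen \cite{Mc} used the Torelli theorem to construct automorphisms of positive entropy on K3 surfaces with no line bundle of positive square. These have no totally degenerate counterpart.

\begin{cor}
If an automorphism $f$ of $X$ acts on $\Lambda_X$ with spectral radius greater than one, then $X$ has a line bundle of positive self-intersection.
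\end{cor}

\begin{proof}
The isometry $g=(f^2)^*$ preserves $q_X$, and hence $\lambda$. So the image of $g-1$ lies in $\Pic X$. Its real span contains the expanding and contracting eigenvectors of $g$ on the hyperbolic lattice $\lambda^\perp$, and these span a plane of signature $(1,1)$.
\end{proof}

\section{Conclusion}

The totally degenerate K3 surfaces over $K$ are parametrized by the points of the torus $\Hom(\Lambda,K^\times)$ whose valuation has positive square, modulo the orthogonal group of $\Lambda$. Each type gives a chart which covers all the points of one valuation, and the moves of Section~\ref{sec:torelli} generate the identifications between charts. Neither the types nor the moves refer to the ground field, which is why the answer is the same in every characteristic.

Two questions remain. We have not treated fields whose valuation is not discrete, where $\lambda$ may be irrational and semistable models do not suffice. Nor have we treated degenerations of type~II, whose periods should involve an elliptic curve as well as the multiplicative group.

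\end{document}
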